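\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{example}{Example}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\pt}{[\mathrm{pt}]}

\title[Nonvanishing of Gromov-Witten invariants]{Nonvanishing of Gromov-Witten invariants of Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every nonsingular projective Calabi-Yau threefold $X$ with $H^1(\O_X)=0$ has a nonzero Gromov-Witten invariant in a nonzero curve class. The classes with this property span $H_2(X,\Q)$, and infinitely many of them carry a nonzero Gopakumar-Vafa invariant whose genus grows quadratically with the degree. The proof compares ideal sheaves of curves with sheaves supported on divisors, and does not assume the Bayer-Macr\`i-Toda conjecture.
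\end{abstract}

\maketitle

\section{Introduction}

A projective Calabi-Yau threefold contains many curves, but their virtual counts can cancel. Nonzero Gromov-Witten invariants are known in the families covered by mirror theorems, and for most extremal birational contractions \cite{W}. To our knowledge, it has been open whether an arbitrary Calabi-Yau threefold, even a simply connected one of Picard rank one, has a single nonzero invariant in a nonzero class. In this paper we show that it does, and that there are enough such classes to span the rational second homology. Our result concerns all genera together. It does not produce rational curves.

The closest earlier work is that of Toda \cite{T}, Feyzbakhsh-Thomas \cite{FT1,FT2} and Feyzbakhsh \cite{F}, who relate curve counts to Donaldson-Thomas invariants of 2-dimensional sheaves. The two walls that we use come from these papers. Their results assume forms of the conjectural inequality of Bayer-Macr\`i-Toda \cite{BMT}, which are known for special threefolds such as the quintic \cite{Li}. The original inequality fails on some Calabi-Yau threefolds \cite{MS}. Without it, Liu \cite{Liu} proved a vanishing theorem: in Picard rank one the Gopakumar-Vafa invariants vanish above a quadratic genus bound. We replace the conjecture by a weaker inequality that always holds, and by an argument in the style of Reider \cite{R}. An induction on the degree of the divisor then shows that the curve counts cannot be confined to a hyperplane. We end with some examples.

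\section{Statement of the result}

Let $X$ be a nonsingular complex projective threefold with
$$K_X\cong\O_X,\qquad H^1(\O_X)=0 .$$
Then $H^2(\O_X)=0$ and $\operatorname{Pic}(X)=H^2(X,\Z)$. Let $\tau$ be the number of numerically trivial line bundles. We take curve classes modulo torsion, and sum all invariants over the lifts.

The Gromov-Witten invariants $N_{g,\beta}$ and the Gopakumar-Vafa invariants $n_{g,\beta}$, for $g\ge0$ and $\beta\ne0$, are related by
$$\sum_{g,\beta}N_{g,\beta}\,\lambda^{2g-2}x^\beta=\sum_{g,\beta}\sum_{r\ge1}\frac{n_{g,\beta}}{r}\Big(2\sin\frac{r\lambda}2\Big)^{2g-2}x^{r\beta}.$$
This relation is triangular on each ray, so one set of invariants vanishes on a ray if and only if the other does. For each $\beta$, only finitely many $n_{g,\beta}$ are nonzero \cite{DIW}.

Let $I_{m,\beta}$ be the Donaldson-Thomas invariant of ideal sheaves $I_Z$ with $[Z]=\beta$ and $\chi(\O_Z)=m$. The DT/PT correspondence \cite{Br} and the MNOP conjecture, proved by Pardon \cite{P}, give
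\begin{equation}\label{mnop}
\frac{\sum_{m,\beta}I_{m,\beta}(-q)^mx^\beta}{\sum_{m\ge0}I_{m,0}(-q)^m}
=\exp\sum_{g,\beta,r}\frac{(-1)^{g-1}n_{g,\beta}}{r}\big(q^{r/2}-q^{-r/2}\big)^{2g-2}x^{r\beta},
\end{equation}
as Laurent series in $q$. This is the only fact about Gromov-Witten theory used in the proof.

Fix a very ample class $H=c_1(\O(1))$ and put $h=H^3$. For a sheaf, complex or numerical K-theory class $E$, set
$$e_i(E)=H^{3-i}\ch_i(E)\quad(i=0,1,2),\qquad \Delta(E)=e_1^2-2e_0e_2\in\Z,$$
and let $\mu=e_1/e_0$ for torsion free sheaves. By the Hodge index theorem a line bundle $L$ has $\Delta(L)\ge0$, with equality only if $c_1(L)$ is numerically proportional to $H$. By Bogomolov's inequality, $\Delta\ge0$ for every $\mu$-semistable torsion free sheaf.

A \emph{surface sheaf} is a sheaf $F$ that is pure of dimension 2. Its \emph{degree} is $s=e_1(F)$ and its \emph{slope} is $t=e_2(F)/e_1(F)$. By Riemann-Roch, $\chi(F(j))-\frac s2(t+j)^2$ is independent of $j$. We call $F$ \emph{semistable} if no subsheaf has larger slope.

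\begin{lemma}\label{surf}
Let $F$ be a semistable surface sheaf of degree $s$ and slope $t$.
\begin{enumerate}
\item There are integers $a_1,\dots,a_s$ with $|a_k-t|\le s+1$ such that, for general $S\in|H|$ and all $i,j$, we have $h^i(F|_S(j))=\sum_kh^i(\P^1,\O(a_k+j))$.
\item $\chi(F(j))-\frac s2(t+j)^2$ is bounded above in terms of $s$ alone.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the standard projection argument \cite[Section 3.3]{HL}. Embed $X$ by $|H|$ and let $p$ be a general linear projection to $\P^2$. It is finite on the support of $F$, and $G=p_*F$ is torsion free of rank $s$ and slope $t-3/2$. The remaining coordinates act by maps $G\to G(1)$. If two consecutive Harder-Narasimhan slopes of $G$ differed by more than 1, these maps would preserve the corresponding step of the filtration, which would then destabilize $F$. So these differences are at most 1. Now apply the Grauert-M\"ulich theorem to each factor and a general line. This proves (1).

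For (2), choose $j$ with $0\le t+j<1$. Then
$$\chi(F(j))\le h^0(F(j))+h^2(F(j))\le\sum_{i\le j}h^0(F|_S(i))+\sum_{i>j}h^1(F|_S(i)),$$
and the right side is bounded by (1).
\end{proof}

We recall what we need from Joyce-Song \cite[Example 3.9, Theorems 3.11 and 5.14]{JS}. In their Hall algebra of stack functions on $\operatorname{Coh}(X)$, the product $A*B$ parametrizes extensions with subobject in $A$ and quotient in $B$. Let $\delta_b$ be the element given by the zero sheaf and the semistable surface sheaves of slope $b$. Let $\epsilon_b=\log\delta_b$, and let $\epsilon^u$ be its component in the numerical class $u$. For a class $w$ of rank one, let $\epsilon^w$ be the element given by the torsion free sheaves of class $w$. All the $\epsilon^\alpha$ lie in a Lie subalgebra, from which there is a Lie algebra homomorphism $\Psi$ to the $\Q$-vector space with basis $z^\alpha$ and bracket
$$[z^\alpha,z^{\alpha'}]=(-1)^{\chi(\alpha,\alpha')}\chi(\alpha,\alpha')\,z^{\alpha+\alpha'}.$$

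The invariants $J(\alpha)\in\Q$ are defined by $\Psi(\epsilon^\alpha)=-J(\alpha)z^\alpha$. They are unchanged by twisting with $\O(1)$, and vanish if there are no semistable sheaves of class $\alpha$. If there are no strictly semistable ones, $J(\alpha)$ is Behrend's weighted Euler characteristic \cite{B} of the moduli space. In particular, for a line bundle $L$,
\begin{equation}\label{rankone}
J([L\otimes I_Z])=\tau\, I_{\chi(\O_Z),[Z]}.
\end{equation}

\begin{defn}
The class $u$ of a surface sheaf is \emph{extremal} if $J(u)\ne0$ and $J(u+l\pt)=0$ for all $l>0$.
\end{defn}

By Lemma \ref{surf}(2), if $J(u)\neq0$ then $u+l\pt$ is extremal for some $l\ge0$. Extremal classes will be the source of our curves. We prove the following.

\begin{theorem}\label{main}
Let $X$ be as above.
\begin{enumerate}
\item The classes $\beta\ne0$ such that $N_{g,\beta}\ne0$ for some $g$ span $H_2(X,\Q)$.
\item There is a constant $c>0$ such that, for infinitely many $\beta$, we have $n_{g,\beta}\ne0$ for some $g\ge c\,(H\cdot\beta)^2$.
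\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{main}}

We first prove a weak form of the Bayer-Macr\`i-Toda inequality, and use it to find surface sheaves with $J\ne0$. We then pass from surface sheaves to curves. In the first two steps, all implied constants depend only on $(X,H)$.

\subsection{A weak Bogomolov-Gieseker inequality}

For a torsion free sheaf $G$ whose Harder-Narasimhan factors have ranks $r_i$ and $\mu$-slopes $\mu_i$, put $\sigma(G)=\sum r_i\mu_i^2$. Bogomolov's inequality gives $e_2(G)\le h\sigma(G)/2$.

\begin{lemma}\label{tf}
For general $S\in|H|$ and $|j|\le2$,
$$\textstyle\sum_ih^i(G|_S(j))=O\big(\rk G+\sigma(G)+|e_2(G)|\big).$$
\end{lemma}

\begin{proof}
Define $\mu$, $\sigma$ and $e_2$ in the same way on a nonsingular linear section $Y$ of $X$, allowing $Y=X$. Let $V$ be $\mu$-semistable of rank $r$ on $Y$, where $\dim Y\ge2$. Let $r_i,\mu_i$ be the Harder-Narasimhan ranks and slopes of its restriction to a general hyperplane section $Y'$. Langer's restriction inequality \cite[Theorem 3.1]{La} states that
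$$h\sum_{i<k}r_ir_k(\mu_i-\mu_k)^2\le\big(c_1(V)^2-2r\ch_2(V)\big)H^{\dim Y-2}.$$
With the Hodge index theorem this gives $\sigma(V|_{Y'})\le2\sigma(V)-2e_2(V)/h$. The Harder-Narasimhan polygon of an extension lies below that of the direct sum, so $\sigma$ is subadditive. The last inequality therefore holds for all torsion free $V$. Applying it twice, we get
$$\sigma(G|_\Gamma)\le4\sigma(G)-6e_2(G)/h$$
for a general hyperplane section $\Gamma$ of $S$. Now
$$h^0(G|_S(j))+h^2(G|_S(j))\le\sum_{i\le j}h^0(G|_\Gamma(i))+\sum_{i>j}h^1(G|_\Gamma(i)).$$
A semistable factor of $G|_\Gamma$ of rank $r$ and slope $\mu$ contributes $O(r(1+\mu^2))$ to the right side. This bounds $h^0$ and $h^2$. Finally $\chi(G|_S(j))=O(e_0+|e_1|+|e_2|)$ and $|e_1|=O(\rk G+\sigma(G))$, which bounds $h^1$.
\end{proof}

Put $\gamma=H\cdot c_2(X)/12h$ and $e_3(E)=\chi(E)-\gamma e_1(E)$. For $b\in\mathbb R$ let
$$e_i^b=\sum_{k=0}^i\frac{(-b)^k}{k!}\,e_{i-k}.$$
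By Riemann-Roch, $e_i^b(E)=e_i(E(-b))$ when $b$ is an integer.

We use tilt stability as in \cite{BMT} and \cite[Section 3 and Appendix B]{BMS}. The heart $\mathcal A_b$ consists of the complexes with cohomology in degrees $-1$ and $0$ such that $\cH^{-1}$ is torsion free with $\mu$-slopes $\le b$, and $\cH^0$ modulo torsion has $\mu$-slopes $>b$. For $a>0$ it carries the slope function
$$\nu_{a,b}=\big(e_2^b-\tfrac{a^2}2e_0\big)\big/e_1^b,$$
which is $+\infty$ when $e_1^b=0$. Let $\cP(a,b)$ be the class of $\nu_{a,b}$-semistable objects with $\nu_{a,b}=0$. A semistable surface sheaf of slope $t$ lies in $\cP(a,t)$ for $a\gg0$. An object $E\in\cP(a,b)$ has the following standard properties.
\begin{enumerate}
\item[(T1)] $\Delta(E)\ge0$, so $e_1^b=(\Delta+a^2e_0^2)^{1/2}\ge a|e_0|$. The $\mu$-slopes of $\cH^{-1}(E)$ are $\le b-a$, and those of $\cH^0(E)$ modulo torsion are $\ge b+a$.
\item[(T2)] No sheaf of dimension $\le1$ maps nontrivially to $E$. Since $\O(j)$ or its shift is stable, $H^0(E(-j))=0$ for $j>b+a$. By Serre duality, also $H^2(E(-j))=0$ for $j<b-a$.
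\item[(T3)] Decrease $a$ along the curve $\nu_{a,b}(E)=0$. If $E$ ever becomes unstable, there is a last point $(a',b')$ up to which it is semistable. There is then an exact sequence $0\to E'\to E\to E''\to0$ in $\mathcal A_{b'}$, with $E',E''\in\cP(a',b')$, that destabilizes $E$ just beyond this point.
\end{enumerate}

The conjecture of \cite{BMT} is the next statement with $\ch_3$ in place of $e_3$ and with $C=0$. The reduction to small $a$ in the proof is due to Macr\`i \cite{M}; see also \cite{BMS}.

\begin{prop}\label{bg}
Put $Q=\Delta+e_0^2$. There is a constant $C>0$ such that, for all $a\ge1$, all $b$ and all $E\in\cP(a,b)$,
$$\phi(E):=e_3^b(E)-\tfrac{a^2}6e_1^b(E)\le C\,Q(E).$$
\end{prop}

\begin{proof}
Note that $Q(E)$ is a positive integer.

Suppose first that $a=1$. After a twist, $0\le b<1$. Put $M=e_1^b(E)=Q(E)^{1/2}\ge1$. Then $e_0,e_1,e_2$ are $O(M)$, so it suffices to bound $\chi(E)$ above by $O(M^2)$. Let $S\in|H|$ be general. By (T2), $H^0(E(-2))=0=H^2(E(2))$, and hence
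\begin{equation}\label{res}
\chi(E)\le h^0(E)+h^2(E)\le\sum_{j=-1,0}h^0(E|_S(j))+\sum_{j=1,2}h^1(E|_S(j)).
\end{equation}
Let $A=\cH^{-1}(E)$, let $T$ be the torsion subsheaf of $\cH^0(E)$, and let $G=\cH^0(E)/T$. We show that each of them contributes $O(M^2)$ to \eqref{res}.

We have $M=-e_1^b(A)+e_1(T)+e_1^b(G)$, a sum of three nonnegative terms. By (T1), $A$ and $G$ have rank $O(M)$ and $\sigma=O(M^2)$. So $e_2^b(A)$ and $e_2^b(G)$ are at most $O(M^2)$. They are also nonnegative, because $A[1]$ is a subobject and $G$ a quotient of the semistable object $E$. Lemma \ref{tf} now handles $A$ and $G$.

It also follows that $e_2^b(T)=O(M^2)$. For a subsheaf $T'\subset T$, the sheaf $\cH^0(E)/T'$ is a quotient of $E$ in $\mathcal A_b$. So it has $e_2^b\ge0$, that is,
$$e_2^b(T/T')\ge-e_2^b(G).$$
Let $T_1\subset T$ be the maximal subsheaf of dimension $\le1$. Let $F_i$ be the Harder-Narasimhan factors of $T/T_1$, with degrees $s_i$ and slopes $t_i$. Then $e_2^b(T)=e_2(T_1)+\sum s_i(t_i-b)$, and the negative terms add up to $e_2^b$ of a quotient of $T$. Therefore
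$$e_2(T_1)+\textstyle\sum s_i|t_i|=O(M^2),\qquad\sum s_i\le M.$$
The sheaf $T_1|_S$ has length $e_2(T_1)$. By Lemma \ref{surf}(1), the total cohomology of $F_i|_S(j)$ has dimension $O(s_i|t_i|+s_i^2)$ for $|j|\le2$. This proves the case $a=1$ and fixes $C$.

For general $a$ we use induction on $Q(E)$. Along the curve $\nu_{a,b}(E)=0$ we have $db/da=-ae_0/e_1^b$, and so
$$\frac{d\phi(E)}{da}=-\frac{a\,\Delta(E)}{3\,e_1^b(E)}\le0 .$$
Thus $\phi(E)$ can only grow as $a$ decreases. If $E$ stays semistable down to $a=1$, we are done. Otherwise we move to the point given by (T3), which we again call $(a,b)$. On $\cP(a,b)$ we have $Q=(e_1^b)^2-(a^2-1)e_0^2$, so by (T1)
$$Q(E)-Q(E')-Q(E'')=2e_1^b(E')e_1^b(E'')-2(a^2-1)e_0(E')e_0(E'')>0.$$
Since $\phi$ is additive, the inequalities for $E'$ and $E''$ imply the one for $E$.
\end{proof}

\subsection{Sheaves on the members of a large linear system}

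Assuming the conjecture of \cite{BMT}, the next result is a special case of \cite{T,FT1}.

\begin{prop}\label{lin}
Let $u_m=[\O(m)]-[\O(-m)]$ and $p=h^0(\O(2m))$. For $m\gg0$,
$$J(u_m)=(-1)^{p-1}\tau^2p\ne0.$$
\end{prop}

\begin{proof}
Let $F$ be a semistable surface sheaf of class $u_m$. Then
$$(e_0,e_1,e_2,e_3)(F)=(0,\,2mh,\,0,\,m^3h/3),$$
and $F\in\cP(a,0)$ for $a\gg0$. We have $\phi(F)=\frac{mh}3(m^2-a^2)$ and $Q(F)=4m^2h^2$. By Proposition \ref{bg}, $F$ becomes unstable at some value of $a$ with $a^2\ge m^2-O(m)$. Let $E',E''\in\cP(a,0)$ be as in (T3).

Since $E'$ destabilizes $F$ for smaller $a$, its rank $r$ is positive, and $E''$ has rank $-r$. Write $e_1(E')=hy'$ and $e_1(E'')=hy''$. Then $y'+y''=2m$, and $y',y''\ge ra$ by (T1). Hence $r=1$ and $a\le m$. Moreover
$$y'^2+y''^2-2a^2\le(2m-a)^2-a^2\le4(m^2-a^2).$$
Applying Proposition \ref{bg} to $E'$ and $E''$ gives
$$\tfrac{mh}3(m^2-a^2)\le Ch^2\big(4(m^2-a^2)+2\big).$$
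So $0\le m^2-a^2=O(1/m)$. But $ha^2=2e_2(E')$ is an integer. Therefore $a=y'=y''=m$ for $m\gg0$.

The object $E'$ is a sheaf, and we have an exact sequence
$$0\to K\to E'\to F\to R\to0,\qquad K=\cH^{-1}(E''),\quad R=\cH^0(E'').$$
By (T1), $R$ and the torsion subsheaf of $E'$ have dimension $\le1$. By (T2), $E'$ is torsion free. Also $K$ is reflexive, since otherwise $K^{**}/K$ would map nontrivially to $K[1]\subset E''$. Thus $E'=L(m)\otimes I_Z$ and $K=L'(-m)$ for line bundles $L,L'$ with $e_1(L)=e_1(L')=0$. The equations $\nu_{m,0}(E')=\nu_{m,0}(E'')=0$ read
$$e_2(L)=e_2(\O_Z),\qquad e_2(L')=e_2(R).$$
By the Hodge index theorem, $L$ and $L'$ are numerically trivial and $Z$ and $R$ have dimension $0$. Then $\Ext^2(R,K)=0$, so $R$ is a summand of $E''$, and $R=0$ by (T2). Comparing $e_3$ shows that $Z$ is empty. We conclude that
$$F\cong L(m)|_D,\qquad D\in|L\otimes L'^{-1}(2m)|.$$

Conversely, all these sheaves are stable. Indeed, a proper pure quotient is $L(m)|_{D'}$ for a divisor $0<D'<D$, and its slope is
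$$m-\frac{H\cdot D'^2}{2H^2\cdot D'}\ge m-\frac{H^2\cdot D'}{2h}>0 .$$
By Kodaira vanishing, each of the linear systems has dimension $p-1$, the restriction $L|_D$ determines $L$, and $H^1(\O_D)=0$. So $\Ext^1(F,F)=H^0(\O_D(D))$ has dimension $p-1$. The moduli space is therefore the bijective image of $\tau^2$ copies of $\P^{p-1}$, and it is nonsingular. The formula follows.
\end{proof}

\subsection{From surface sheaves to curves}

Fix an extremal class $u$ of degree $s$. Let $n\gg0$ and put
$$v=[\O_X]+u(-n).$$
Let $t=-n+O(1)$ be the slope of $u(-n)$. In this subsection the implied constants may depend on $u$, but not on $n$. Up to duality, $v$ is the class of a Joyce-Song pair, as in \cite{FT2,F}. Here we work entirely within $\operatorname{Coh}(X)$.

Call a sheaf \emph{$b$-negative} if it is zero, or is a surface sheaf all of whose nonzero subsheaves have slope $\le b$. This property passes to subsheaves and extensions.

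\begin{lemma}\label{gap}
Suppose that $v=[I]+\sum[F_i]$, where $I$ is torsion free of rank one and the $F_i$ are surface sheaves of degrees $s_i$ and slopes $t_i$. Suppose that $s'=\sum s_i$ is $O(1)$.
\begin{enumerate}
\item If all $t_i\le-n/3$, then $s'\le3s$.
\item If all $t_i\le t$, then $s'\le s$. If moreover $s'=s$, then $[I]=[\O_X]-l\pt$ for some $l\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inequality $\Delta(I)\ge0$ says that
\begin{equation}\label{hodge}
e_2(I)=\textstyle\sum s_i|t_i|-s|t|\le(s-s')^2/2h=O(1).
\end{equation}
Divide by $n$ to get the two bounds on the integer $s'$. In the last case $e_1(I)=e_2(I)=0$, and the Hodge index theorem gives the class of $I$.
\end{proof}

\begin{lemma}\label{quot}
Let $E$ be a sheaf of class $v$ whose torsion subsheaf is $t$-negative of degree $\le s$. Then $E$ has a nonzero $t$-negative quotient of degree $\le s$.
\end{lemma}

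\begin{proof}
Given a surface sheaf that is a quotient of $E$, we can apply Lemma \ref{gap} to it together with the torsion subsheaf and the torsion free quotient of the kernel. So a $(-n/3)$-negative quotient of degree $O(1)$ has degree $\le3s$, and a $t$-negative one has degree $\le s$.

Among the $(-n/3)$-negative quotients of $E$ of degree $\le3s$, choose one of maximal degree and call it $F$. It may be zero. Let $E'$ be the kernel, let $T$ be the torsion subsheaf of $E'$, and write $E'/T=L\otimes I_Z$. The class $c_1(u)-c_1(L)$ is numerically that of an effective divisor of bounded degree, so $L$ belongs to a finite set independent of $n$. Put $j=\lfloor2n/5\rfloor$.

We claim that $H^2(E'(j))=0$. If not, Serre duality gives a nonsplit extension
$$0\to\O(-j)\to G\to E'\to0 .$$
The torsion subsheaf of $G$ injects into $T$, so it has bounded degree and $e_2\le0$. Hence the torsion free quotient $\bar G$ of $G$ has rank 2 and satisfies
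$$e_1(\bar G)=-jh+O(1),\qquad e_2(\bar G)\ge j^2h/2-O(n).$$
So $\Delta(\bar G)<0$. There is then an exact sequence $0\to G_1\to\bar G\to G_2\to0$, where $G_1,G_2$ are torsion free of rank one with $\mu$-slopes $\mu_1>\mu_2$. Since $\Delta(G_i)\ge0$,
$$\mu_1+\mu_2=-j+O(1),\qquad\mu_1^2+\mu_2^2\ge j^2-O(n).$$
Thus $\mu_1-\mu_2\ge j-O(1)$ and $\mu_2\le-j+O(1)$. In particular $G_2$ is not a quotient of $E'$, so the map $\O(-j)\to G_2$ is nonzero. It follows that
$$\O(-j)\subset G_2\subset\O(D')(-j)$$
for an effective divisor $D'$ of degree $h(\mu_2+j)=O(1)$.

The sheaf $F'=G_2/\O(-j)$ is a quotient of $E'$, and it is nonzero because the extension does not split. It is a subsheaf of $\O_{D'}(D')(-j)$, and the sheaves $\O_{D'}(D')$ form a bounded family. So $F'$ is $(-j+O(1))$-negative, hence $(-n/3)$-negative. The resulting extension of $F$ by $F'$ is a quotient of $E$ that contradicts the choice of $F$. This proves the claim.

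Next, $H^0(T(j))=0$. Otherwise $T$ would contain $\O_{D'}(-j)$ for a divisor $D'$ of degree $\le s$, and this sheaf has slope $-j+O(1)>t$. By the claim and Serre vanishing,
$$\chi(E'(j))\le h^0(E'(j))\le h^0(L(j))=\chi(\O(j))+\tfrac{j^2}2e_1(L)+je_2(L)+O(1).$$
Let $s_i,t_i$ be the degrees and slopes of the Harder-Narasimhan factors of $F$. We have $\chi(E(j))=\chi(\O(j))+\frac s2(t+j)^2+O(1)$ and $e_1(L)\le s-\sum s_i$. So Lemma \ref{surf}(2) gives
\begin{equation}\label{chi}
s(t+j)^2\le j^2\Big(s-\sum s_i\Big)+2je_2(L)+\sum s_i(t_i+j)^2+O(1).
\end{equation}
Put
\begin{equation}\label{d}
d:=e_2(\O_Z)-e_2(T)=e_2(L)-st+\sum s_it_i .
\end{equation}
Then $d\ge0$, and \eqref{chi} can be rewritten as
\begin{equation}\label{key}
(|t|-2j)\,d+\sum s_i|t_i|(t_i-t)\le|t|\,e_2(L)+O(1).
\end{equation}

Suppose that all $t_i>t$. The right side of \eqref{key} is $O(n)$, while $|t|-2j\ge n/5-O(1)$ and $|t_i|\ge n/3$. So $d$ and all the $t_i-t$ are $O(1)$. The two expressions in \eqref{d} then show that $T=0$ and $\sum s_i=s$. Therefore $e_1(L)=0$, so $e_2(L)\le0$ and the right side of \eqref{key} is at most $O(1)$. But $F\neq0$, and each $s_i(t_i-t)$ is a positive element of $\frac1{2s}\Z$. So the left side is at least $n/6s$, a contradiction.

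Hence the last Harder-Narasimhan factor of $F$ has slope $\le t$. It is the required quotient.
\end{proof}

\begin{prop}\label{wall}
Put $\chi_n=\chi(u(-n))$. For $n\gg0$, the difference
$$J(v)-(-1)^{\chi_n-1}\tau\chi_nJ(u)$$
is a finite linear combination of products $J(w)J(u_1)\cdots J(u_k)$. Here $k\ge1$, the $u_i$ are classes of surface sheaves of degree $<s$ and total degree $\le s$, and $w=v-\sum u_i$.
\end{prop}

\begin{proof}
Let $\mathsf F$ be the Hall algebra element of all $t$-negative sheaves, including zero. Let $\mathsf I$ be the sum of the $\epsilon^w$ over rank one classes with $e_1(w)\ge0$. Let $\mathcal S$ be the set of classes $v-[F]$, where $F$ is $t$-negative of degree $\le s$.

We first check that all sums below are finite. Consider a decomposition $v=[I]+\sum[F_i]$, with $I$ torsion free, $e_1(I)\ge0$, and the $F_i$ semistable of slope $\le t$. By \eqref{hodge}, there are finitely many possibilities for the degrees and slopes of the $F_i$. The $\chi(F_i)$ are bounded above by Lemma \ref{surf}(2). So is $\chi(I)$, since curves of bounded degree have arithmetic genus bounded above. The sum of these numbers is fixed. Hence only finitely many Hilbert polynomials occur, and the sheaves form bounded families \cite[Theorem 3.3.7]{HL}.

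For $w\in\mathcal S$, let $\mathcal U_w$ be the set of sheaves of class $w$ whose torsion subsheaf is $t$-negative of degree $\le e_1(w)$. Let $\mathcal R_w\subset\mathcal U_w$ consist of those with no nonzero $t$-negative quotient of degree $\le e_1(w)$. We claim that $E\in\mathcal U_w$ if and only if there is an exact sequence
\begin{equation}\label{filt}
0\to E'\to E\to F\to0,\qquad E'\in\mathcal R_{w'},\quad w'=w-[F]\in\mathcal S,
\end{equation}
with $F$ $t$-negative, and that $E'$ is then unique.

Given \eqref{filt}, the torsion subsheaf of $E$ is an extension of a subsheaf of $F$ by the torsion subsheaf of $E'$. So $E\in\mathcal U_w$.

Conversely, let $E\in\mathcal U_w$, and let $F$ be a $t$-negative quotient of degree $\le2s$ with kernel $E'$. Apply Lemma \ref{gap}(2) to $F$, the torsion subsheaf $T'$ of $E'$, and a $t$-negative sheaf of class $v-w$. This gives $e_1(F)+e_1(T')\le e_1(w)$. So $w'\in\mathcal S$ and $E'\in\mathcal U_{w'}$. If we choose $F$ of maximal degree, then $E'\in\mathcal R_{w'}$.

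For uniqueness, let $E''$ be a second such subsheaf. Then $E/(E'\cap E'')$ is $t$-negative of degree $\le2s$, hence of degree $\le e_1(w)$. So $E'/(E'\cap E'')$ is $t$-negative of degree $\le e_1(w')$, and must be zero. By symmetry $E'=E''$, and the claim is proved.

The set $\mathcal U_w$ is the image of a finite type stack of extensions. The set $\mathcal R_w$ is obtained from it by removing the extensions of nonzero $t$-negative sheaves by elements of the $\mathcal U_{w'}$. So both are constructible. Let $\mathsf R$ be the Hall algebra element given by the $\mathcal R_w$. The torsion filtration and the filtration \eqref{filt} are both canonical, so
$$(\mathsf F*\mathsf I)_w=(\mathsf R*\mathsf F)_w\qquad\text{for all }w\in\mathcal S .$$
By Lemma \ref{quot}, $\mathsf R_v=0$. By the Harder-Narasimhan filtration, $\mathsf F$ is the product of the $\exp\epsilon_b$ over $b\le t$, in decreasing order of $b$. Therefore
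$$0=\big(\mathsf F*\mathsf I*\mathsf F^{-1}\big)_v=\Big(\prod_{b\le t}\exp(\operatorname{ad}\epsilon_b)\ \mathsf I\Big)_v .$$

Apply $\Psi$. The term with no bracket gives $-J(v)$. Every other term is of the type stated in the proposition, except for the single brackets $[\epsilon^{u_1},\epsilon^w]$ with $u_1$ of degree $s$. For these, Lemma \ref{gap}(2) gives
$$w=[\O_X]-l\pt,\qquad u_1=u(-n)+l\pt,\qquad l\ge0 .$$
Since $u$ is extremal, only $l=0$ contributes. We have $J([\O_X])=\tau$ and $\chi(u(-n),[\O_X])=-\chi_n$, so its contribution is $(-1)^{\chi_n-1}\tau\chi_nJ(u)$.
\end{proof}

\subsection{End of the proof}

We begin with part (1). Suppose that $N\in H^2(X,\Q)$ vanishes on every class with a nonzero Gromov-Witten invariant. We must show that $N=0$. By \eqref{mnop}, $N\cdot\beta=0$ whenever some $I_{m,\beta}\ne0$.

We prove by induction on $s$ that there is a constant $C_s$ with the following property: if $u$ is the class of a surface sheaf of degree $s$ and $J(u)\ne0$, then
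\begin{equation}\label{ind}
N\cdot H\cdot c_1(u)=0,\qquad|N\cdot\ch_2(u)|\le C_s .
\end{equation}
We may assume that $u$ is extremal. For $n\gg0$ we have $\chi_n\ne0$. So by Proposition \ref{wall} there is a decomposition
$$[\O_X]+u(-n)=w+u_1+\dots+u_k,\qquad0\le k\le s,$$
where $J(w)\ne0$, all $J(u_i)\ne0$, and the $u_i$ have degree $<s$. Write $w=[L\otimes I_Z]$. By \eqref{rankone}, $N\cdot[Z]=0$, and so $N\cdot\ch_2(w)=N\cdot c_1(L)^2/2$. The class $c_1(L)=c_1(u)-\sum c_1(u_i)$ lies in a finite set that depends only on $s$. Together with the induction hypothesis, this gives
$$\big|N\cdot\ch_2(u)-n\,N\cdot H\cdot c_1(u)\big|\le C_s$$
for all large $n$, with $C_s$ independent of $u$ and $n$. Letting $n\to\infty$ proves \eqref{ind}.

Apply \eqref{ind} to the class $u_m$ of Proposition \ref{lin}. We get $N\cdot H^2=0$. This holds for every very ample $H$, so the quadratic form $A\mapsto N\cdot A^2$ vanishes on all of $H^2(X,\Q)$. In particular $N\cdot H^2=N^2\cdot H=0$. By the Hodge index theorem, $N=0$.

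For part (2), let $s$ be the least degree of a surface sheaf class with $J\ne0$. It exists by Proposition \ref{lin}. Let $u$ be extremal of degree $s$, and put $D=c_1(u)$. All the products in Proposition \ref{wall} now vanish. Define $\beta_n$ and $m_n$ by $\ch(v)=e^D(1,0,-\beta_n,-m_n)$. Then for $n\gg0$,
\begin{equation}\label{explicit}
I_{m_n,\beta_n}=(-1)^{\chi_n-1}\chi_nJ(u)\ne0,
\end{equation}
where
$$H\cdot\beta_n=sn+O(1),\qquad m_n=-sn^2/2+O(n).$$
The term indexed by $(g,\beta,r)$ in \eqref{mnop} starts with $q^{r(1-g)}$. So \eqref{explicit} implies that there are triples $(g_i,\alpha_i,r_i)$ with
$$n_{g_i,\alpha_i}\ne0,\qquad\beta_n=\sum r_i\alpha_i,\qquad-m_n\le\sum r_i(g_i-1).$$
For at least one $i$,
$$\frac{g_i-1}{H\cdot\alpha_i}\ge\frac{-m_n}{H\cdot\beta_n}=\frac n2-O(1).$$
Since $H\cdot\alpha_i\le sn+O(1)$, this gives $g_i\ge(H\cdot\alpha_i)^2/3s$ for large $n$. These genera tend to infinity with $n$, and each class has only finitely many nonzero Gopakumar-Vafa invariants. So infinitely many classes $\alpha_i$ occur. This proves part (2) with $c=1/3s$. \qed

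\section{Examples}

\begin{example}[The quintic]
Let $X\subset\P^4$ be a nonsingular quintic and $S$ a hyperplane section. The class $u=[\O_S]$ has the least possible degree, and it is extremal with $J(u)=5$ \cite{AFKPS}. With $k=n+1\gg0$, formula \eqref{explicit} reads
$$I_{-5k(k+1)/2,\;kH^2}=(-1)^{p_k-1}\,5p_k,\qquad p_k=\binom{k+3}3-\binom{k-2}3 .$$
This is the signed Euler characteristic of the $\P^{p_k-1}$-bundle over $|H|$ that parametrizes complete intersections of type $(1,k)$. These are the curves on the Castelnuovo bound studied in \cite{LR,AFKPS}.
\end{example}

\begin{example}[Abelian threefolds and their quotients]
There are free quotients $X$ of abelian threefolds with $K_X\cong\O_X$ and $H^1(\O_X)=0$ \cite{OS}. Theorem \ref{main} applies to them, although they contain no rational curves. So the theorem cannot be restricted to genus zero.

The hypothesis $H^1(\O_X)=0$ is also needed. On an abelian threefold, all $N_{g,\beta}$ with $\beta\ne0$ vanish. More generally, if $K_X\cong\O_X$ and $H^1(\O_X)\ne0$, then $H^2(\O_X)\ne0$, and curve classes cannot span $H_2(X,\Q)$.
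\end{example}

\begin{example}[Almost complex structures]
Let $X$ be as in Theorem \ref{main}, and take any almost complex structure tamed by a K\"ahler form. The algebraic and symplectic Gromov-Witten invariants agree \cite{LT}. So the classes of closed pseudoholomorphic curves for this structure span $H_2(X,\Q)$.
\end{example}

\end{document}
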